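# Covering the line with a closed nullset along every uncountable set

Claude

*Autonomous unpublished manuscript*

**Abstract.** It is consistent with ZFC that for every uncountable $X\subseteq\mathbb R$ there is a closed Lebesgue null set $F$ with $X+F=\mathbb R$, and that the same holds in $2^\omega$. This strengthens the theorem of Goldstern, Kellner, Shelah and Wohofsky that the Borel conjecture and its dual can hold together. We also prove that the Laver, Mathias and Miller models contain uncountable strongly meager sets, answering a question of Judah and Shelah.

## 1. Introduction

For which $X\subseteq\mathbb R$ is there a closed nullset $F$ with $X+F=\mathbb R$? No countable set qualifies. Erdős, Kunen and Mauldin [EKM] proved that every perfect set does. Elekes and Steprāns [ES] found such an $X$ of size at most $\operatorname{cof}(\mathcal N)$, hence consistently of size less than $\mathfrak c$, with $F$ compact. Their theorem has been extended to other groups [ET, A] and to sets $F$ of Hausdorff dimension zero [M], and the cardinal bound has been improved [Ci]. These results produce *some* small $X$. We show that consistently *every* uncountable $X$ qualifies.

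There are two classical obstructions.

- A set $X$ has *strong measure zero* if and only if $X+F\ne\mathbb R$ for every meager $F$ [GMS]. The Borel conjecture (BC) says that all such sets are countable. Laver [L] proved it consistent.
- A set $X$ is *strongly meager* if $X+F\ne\mathbb R$ for every null $F$. The dual Borel conjecture (dBC) says that all such sets are countable. Carlson [Ca] proved it consistent.

The strongest previous result in this direction is the consistency of BC+dBC, due to Goldstern, Kellner, Shelah and Wohofsky [GKSW].

Both classes are contained in the class $\mathcal E^*$ of sets $X$ such that $X+F$ is not the whole group for any $F_\sigma$ nullset $F$. The statement $\mathrm{BC}(\mathcal E^*)$, that all these sets are countable, is the strongest of the Borel conjectures compared in [Ci]. To my knowledge its consistency was open.

Write $\mathbb T=\mathbb R/\mathbb Z$.

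**Theorem A.** *Assume CH. There is a proper $\aleph_2$-c.c. forcing extension in which $\mathfrak c=\aleph_2$ and the following holds for $G=\mathbb R^d$, $\mathbb T$ and $2^\omega$. For every uncountable $X\subseteq G$ there is a closed Haar null set $F\subseteq G$ with*
$$X+F=G.$$
*Moreover, every point of $G$ lies in $x+F$ for uncountably many $x\in X$.*

Thus $\mathrm{BC}(\mathcal E^*)$ is consistent. This also gives a new and much shorter proof of the consistency of BC+dBC.

It has been open whether dBC already holds in Laver's model. The problem, for the Laver and Miller models, goes back to Judah and Shelah [JS]; see [Ci, §2] and the introduction of [GKSW]. It was known that Laver's model has no strongly meager set of size $\mathfrak c$ [BS1], and that dBC fails if $\mathfrak d=\aleph_1$ [B].

A *slalom* in a product $\prod_j Y_j$ of finite sets is a subset $\prod_j\mathcal S(j)$ with $|\mathcal S(j)|\le2^j$. Let $\mathfrak l$ be the least cardinal such that every such product is covered by $\mathfrak l$ slaloms (see [K]). An extension has the *Laver property* if every ground-model product of finite sets is still covered by the ground-model slaloms.

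**Theorem B.** *If $\mathfrak l=\aleph_1$, then each of $\mathbb R$, $\mathbb T$ and $2^\omega$ contains an uncountable strongly meager set. Under CH, this set can be chosen to remain strongly meager in every $\omega_1$-preserving extension with the Laver property. In particular, dBC fails in the Laver, Mathias and Miller models.*

This also answers negatively the question in [GKSW] whether one Laver real must make every old uncountable set non-strongly meager.

**Method.** The model for Theorem A is a countable support iteration of Laver-type forcings. For the circle, two consecutive iterands add integers $k_m$ such that the leading digits of the sequences $(k_mx)_m$, $x\in X$, fill a fixed product $\prod_m\mathbb Z/b_m$ up to finite changes. It then suffices to preserve a covering of this product by old translates of a fixed compact nullset.

In [ES] such coverings come from slaloms, and in Laver's model from the Laver property, which Theorem B rules out here. Instead we make the nullset pseudorandom and measure sets of successors by $\ell^{2r}$ norms of Fourier transforms. The key Lemma 2.3 shows that the covering can be maintained at the cost of raising $r$ by one.

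Adding a Laver real before a forcing with probabilistic combinatorics follows [GKSW], which builds on [BS2]. The loss of an exponent in Lemma 2.3 was suggested by the Tomas–Stein restriction argument.

Sections 2–7 prove Theorem A. Section 8 proves Theorem B and is independent of them. Standard facts about proper forcing are in [BJ]. Stronger conditions are smaller, and "almost all" means all but finitely many.

## 2. The finite combinatorics

### Large sets

Let $H$ be a finite abelian group and $A\subseteq H$. For $T\subseteq H$ put
$$E(T)=\{y\in H:T-y\subseteq A\}.$$
Let $\lambda_T$ be the measure on $H$ that gives mass $2^{|T|}/|H|$ to each point of $E(T)$ and no mass to other points. Call $A$ *$J$-independent* if $|\lambda_T(H)-1|\le1/J$ whenever $|T|\le J$.

**Lemma 2.1.** *For each $J$, every sufficiently large finite abelian group has a $J$-independent subset.*

*Proof.* Choose $A$ uniformly at random. For fixed $T$ with $|T|\le J$, the variable $\lambda_T(H)$ has mean 1. Adding or removing one point of $A$ changes it by at most $J2^J/|H|$. By McDiarmid's inequality, it deviates from 1 by more than $1/J$ with probability at most $2\exp(-2|H|J^{-4}4^{-J})$. There are at most $(|H|+1)^J$ such sets $T$. ∎

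We define powers of two $b_m$ recursively. Given $b_j$ for $j<m$, put
$$B_m=2^{\sum_{j<m}b_j},\qquad a=a_m=2^{m+2}B_m,$$
and, suppressing the dependence on $m$,
$$w_0=a,\qquad w_{c+1}=2^{6w_c^2},\qquad \varepsilon_c=a^{-3(m+1-c)},\qquad J=2w_m.$$
Choose $b_m$ so large that every abelian group of order $b_m$ has a $J$-independent subset. Note that $J\ge8$ and $a\ge3(m+1)$.

Fix $G\in\{\mathbb T,2^\omega\}$. Let $H_m=\mathbb Z/b_m$ if $G=\mathbb T$, and let $H_m$ be the $\mathbb F_2$-vector space of size $b_m$ otherwise. Fix a $J$-independent $A_m\subseteq H_m$. We make these choices computably. The numerical parameters do not depend on $G$.

For $c\le m$, call $U\subseteq H_m$ *$c$-large* if it has a *core*: a set $T_0\subseteq H_m$ with $|T_0|\le w_c$ such that
$$\lambda_T(H_m\setminus U)\le\varepsilon_c\quad\text{whenever }T_0\subseteq T\text{ and }|T|\le J-w_c.$$

**Lemma 2.2.**

1. *If $|T|\le a$, then $E(T)$ is $0$-large.*
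2. *If $c<m$, an intersection of at most $a^3$ many $c$-large sets is $(c+1)$-large.*
3. *Every $c$-large set is nonempty.*

*Proof.* For (1) use the core $T$. For (2) take the union of the cores, noting that $a^3w_c\le w_{c+1}$ and $a^3\varepsilon_c=\varepsilon_{c+1}$. For (3), a core $T_0$ satisfies $|T_0|\le J-w_c$ and $\lambda_{T_0}(H_m)\ge7/8>\varepsilon_c$. ∎

### Fourier norms

Let $\Gamma$ be a finite abelian group and $\nu:\Gamma\to\mathbb R$. For a character $\chi$ put $\hat\nu(\chi)=\sum_k\nu(k)\chi(k)$. For an integer $r\ge1$, let $\|\nu\|_r$ be the $\ell^{2r}$ norm of $\hat\nu$. Then
$$\|\nu\|_r^{2r}=\sum_\chi|\hat\nu(\chi)|^{2r}=|\Gamma|\sum_{k_1+\dots+k_r=k_{r+1}+\dots+k_{2r}}\ \prod_i\nu(k_i).\tag{1}$$
These norms are nonincreasing in $r$ and are at least $|\nu(\Gamma)|$, where $\nu(S)=\sum_{k\in S}\nu(k)$. By (1), $0\le\nu'\le\nu$ implies $\|\nu'\|_r\le\|\nu\|_r$. For any fixed signs and any $g\in\Gamma$, Fourier inversion gives
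$$|\Gamma|\sum_{\pm k_1\pm\dots\pm k_{2r}=g}\ \prod_i\nu(k_i)\le\|\nu\|_r^{2r}.\tag{2}$$

**Lemma 2.3.** *Let $c<m$ and $1\le r\le m$. Suppose that $\nu\ge0$, that $\|\nu\|_r\le a=a_m$, and that $U_k\subseteq H_m$ is $c$-large for each $k\in\Gamma$. Let $U$ be the set of $y\in H_m$ for which there is $\nu'$ such that*

- *$0\le\nu'\le2^{b_m}\nu$, and $\nu'(k)=0$ unless $y\in U_k$;*
- *$\nu'(\Gamma)\ge\nu(\Gamma)-2/a$;*
- *$\|\nu'\|_{r+1}\le\|\nu\|_{r+1}+1/a$.*

*Then $U$ is $(c+1)$-large.*

*Proof.* Put $w=w_c$, $q=2r+2$ and $\theta=2^{-5w^2}$. Then $q\le a\le w$ and $1/J\le\theta$. Let $T_k$ be a core of $U_k$, and let
$$T^*=\{t\in H_m:\nu\{k:t\in T_k\}>\theta\}.$$
Since $\nu(\Gamma)\le a$, we have $|T^*|\le aw/\theta\le w_{c+1}$. We show that $T^*$ is a core of $U$.

Fix $T\supseteq T^*$ with $|T|\le J-w_{c+1}$. Define
$$R_k=T_k\setminus T,\qquad g_k=2^{|R_k|}\mathbf 1_{E(R_k)},\qquad \Delta_y(k)=(g_k(y)-1)\nu(k).$$
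By (1),
$$\int\|\Delta_y\|_{r+1}^q\,d\lambda_T(y)=|\Gamma|\sum\ \prod_{i=1}^q\nu(k_i)\int\prod_{i=1}^q(g_{k_i}-1)\,d\lambda_T,\tag{3}$$
where the sum is over $k_1+\dots+k_{r+1}=k_{r+2}+\dots+k_q$.

First consider tuples for which $R_{k_1},\dots,R_{k_q}$ are pairwise disjoint. For $I\subseteq\{1,\dots,q\}$, the integral of $\prod_{i\in I}g_{k_i}$ equals $\lambda_{T'}(H_m)$, where $T'=T\cup\bigcup_{i\in I}R_{k_i}$. As $qw\le w_{c+1}$, we have $|T'|\le J$, so this is within $\theta$ of 1. Expanding the product shows that the last integral in (3) has absolute value at most $2^q\theta$. These tuples therefore contribute at most $2^q\theta a^q$.

For the other tuples, bound that integral by $2\cdot2^{wq}$. Fix $i<j$. Since $R_{k_i}$ misses $T^*$,
$$\sum_{k_i,k_j:\ R_{k_i}\cap R_{k_j}\ne\emptyset}\nu(k_i)\nu(k_j)\le aw\theta.$$
For fixed $k_i,k_j$, inequality (2) bounds $|\Gamma|$ times the sum over the remaining $2r$ variables by $a^{2r}$. Summing over $i<j$, these tuples contribute at most $q^2w2^{wq}\theta a^q$.

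Thus (3) is at most $2^{2w^2}\theta a^q$. By Markov's inequality,
$$\lambda_T\{y:\|\Delta_y\|_{r+1}>1/a\}\le2^{2w^2}\theta a^{2q}\le2^{-w^2}\le a^{-a}\le\varepsilon_c.$$

Next put $L(y)=\sum_{k:\,y\notin U_k}g_k(y)\nu(k)$. Since $|T\cup T_k|\le J-w$,
$$\int L\,d\lambda_T=\sum_k\nu(k)\,\lambda_{T\cup T_k}(H_m\setminus U_k)\le a\varepsilon_c.$$
Hence $\lambda_T\{L>1/a\}\le a^2\varepsilon_c$.

If $\|\Delta_y\|_{r+1}\le1/a$ and $L(y)\le1/a$, put $\nu'(k)=g_k(y)\mathbf 1_{U_k}(y)\nu(k)$. Then $0\le\nu'\le\nu+\Delta_y$ and $\nu'(\Gamma)=\nu(\Gamma)+\Delta_y(\Gamma)-L(y)$, so $\nu'$ witnesses $y\in U$. Therefore $\lambda_T(H_m\setminus U)\le(a^2+1)\varepsilon_c\le\varepsilon_{c+1}$. ∎

## 3. Tasks and defects

A *task of class $c$* is a sequence $\tau$ of sets $\tau(m)\subseteq H_m$ such that $\tau(m)$ is $c$-large for all $m\ge c$. Identify $H_m$ with a set of integers. For $y\in\omega^\omega$ write
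$$\tau\sqsubseteq_ny\iff(\forall m\ge n)\ y(m)\in\tau(m),$$
and write $\tau\sqsubseteq y$ if this holds for some $n$. Lemma 2.2 gives two facts.

**(T1)** The class of a task may be raised at will. Intersecting, for each $m$, the $m$-th terms of at most $m+1$ tasks of class $c$ gives a task of class $c+1$. The termwise intersection of $s$ tasks of class $c$ is a task of class $\max(c,s)+1$.

**(T2)** For countably many tasks $\tau_i$, of classes $c_i$, there is $y$ with $\tau_i\sqsubseteq y$ for all $i$. Indeed, choose $y(m)$ in the $m$-large set $\bigcap\{\tau_i(m):i\le m,\ c_i<m\}$.

Put $r_0=1$ and $r_{i+1}=a_{r_i}$. The *defect* $\operatorname{def}(S)$ of a subset $S$ of a finite abelian group $\Gamma$ is the least $i$ such that some probability measure $\nu$ supported in $S$ has $\|\nu\|_{r_i}\le r_i$. Such a $\nu$ also works for all larger $i$. We have $\operatorname{def}(\Gamma)=0$, and only the empty set has infinite defect. Since $r_{i+1}\ge2r_i$, restricting and normalizing gives:
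$$\text{if }\nu\text{ witnesses }\operatorname{def}(S)\le i\text{ and }\nu(S')\ge2^{-e},\text{ then }\operatorname{def}(S')\le i+e.\tag{4}$$

**Lemma 3.1.** *Let $S\subseteq\Gamma$ be nonempty, and let $\tau^k$, $k\in S$, be tasks of class $c$. There is a task $\sigma$ of class $c+2$ such that, for every $y$, the set*
$$S_y=\{k\in S:(\forall m)\ (y(m)\in\sigma(m)\Rightarrow y(m)\in\tau^k(m))\}$$
*satisfies $\operatorname{def}(S_y)\le\operatorname{def}(S)+1$.*

*Proof.* Let $i=\operatorname{def}(S)$ and $r=r_i$. There are at most $B_r$ possible values of $\tau^k\restriction r$. Restrict a measure witnessing the defect to the most likely value and normalize. This gives a probability measure $\nu$ with $\|\nu\|_r\le rB_r$, on whose support $\tau^k\restriction r$ is constant. Let $\sigma\restriction r$ be that constant.

For $m\ge r$ we define $\sigma(m)$ together with a set $\mathcal M_m$ of at most $B_m$ measures, each satisfying $\|\rho\|_r\le rB_m\le a_m$. Start with $\mathcal M_r=\{\nu\}$.

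If $m<c+2$, put $\sigma(m)=\emptyset$ and $\mathcal M_{m+1}=\mathcal M_m$. Otherwise apply Lemma 2.3 to each $\rho\in\mathcal M_m$, with $U_k=\tau^k(m)$ for $k\in S$ and $U_k=H_m$ for $k\notin S$. Let $\sigma(m)$ be the intersection of the resulting sets, which is $(c+2)$-large. For $\rho\in\mathcal M_m$ and $h\in\sigma(m)$, choose a measure $\rho^h$ as provided by the lemma. Add all these measures to $\mathcal M_m$ to form $\mathcal M_{m+1}$. The required bounds persist because $\rho^h\le2^{b_m}\rho$ and $b_m+1\le2^{b_m}$.

Given $y$, put $\nu_r=\nu$. Put $\nu_{m+1}=\nu_m^{y(m)}$ if $y(m)\in\sigma(m)$, and $\nu_{m+1}=\nu_m$ otherwise. Since $\sum_{m\ge1}1/a_m\le1/4$, we always have
$$\nu_m(\Gamma)\ge1/2,\qquad\|\nu_m\|_{r+1}\le rB_r+1/4.$$
The supports decrease, and each point outside $S_y$ is eventually excluded. As $S$ is finite, some $\nu_m$ is supported in $S_y$. Its normalization has $\|\cdot\|_{r+1}$-norm at most $2rB_r+1/2\le a_r=r_{i+1}$. Since $r+1\le r_{i+1}$, it witnesses $\operatorname{def}(S_y)\le i+1$. ∎

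## 4. The forcing

Let $\mathbf\Gamma=(\Gamma_{m,n})_{m,n<\omega}$ be any array of finite abelian groups. Let $K_m$ be the disjoint union of the $\Gamma_{m,n}$, $n<\omega$. Call $M\subseteq K_m$ *positive* if
$$\sup_n\big(n-\operatorname{def}(M\cap\Gamma_{m,n})\big)=\infty.$$
The set $K_m$ is positive, and deleting finitely many points preserves positivity. By (4), when a positive set is split into finitely many pieces, one piece is positive.

A condition in $\mathbb L(\mathbf\Gamma)$ is a tree $p\subseteq\bigcup_m\prod_{j<m}K_j$ with a stem, such that $\operatorname{succ}_p(t)=\{k:t^\frown k\in p\}$ is positive for every $t\in p$ extending the stem. The order is inclusion. This forcing does not depend on $G$. If all $\Gamma_{m,n}$ are trivial, it is Laver forcing.

"Node" will always mean a node extending or equal to the stem. We write $p_t$ for the subtree of elements comparable with $t$. An extension is *pure* if it has the same stem.

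Let $\dot f$ name an element of a ground-model product of finite sets. Say that $p$ *reads* $\dot f$ if for every node $t$ there is an element $f^t$ of that product such that:

- $p_t$ forces $\dot f(m)=f^t(m)$ for all $m\le|t|$;
- for each $j$, almost all $k\in\operatorname{succ}_p(t)$ satisfy $p_{t^\frown k}\Vdash\dot f\restriction j=f^t\restriction j$.

We call $f^t$ the *limit at $t$*. It is unique, and $f^{t^\frown k}\to f^t$ as $k$ leaves finite sets. It belongs to every ground-model closed set that $p_t$ forces to contain $\dot f$. Every extension of $p$ reads $\dot f$ with the same limits.

**Lemma 4.1.** *Let $p\in\mathbb L(\mathbf\Gamma)$.*

1. *If $D$ is open dense, there is a pure extension $q$ of $p$ such that every branch of $q$ passes through a node $u$ with $q_u\in D$.*
2. *Any name for an element of a given finite set is decided by a pure extension of $p$.*
3. *Any $\dot f$ as above is read by a pure extension of $p$.*

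*Proof.* For (1) and (2), call a node $t$ good if $p_t$ has a pure extension of the required kind. If $t$ has a positive set of good successors, then $t$ is good: take the union of their witnesses, in case (2) after passing to a positive set on which the decided value is constant. So if the stem is not good, there is a pure extension of $p$ with no good nodes. Extend it to a condition that lies in $D$, or decides the name. The stem of that condition is good, a contradiction.

For (3), construct the tree level by level. Each node $t$ that we keep comes with a condition $p(t)\le p$ with stem $t$, starting with $p$ itself. Choose successive pure extensions $p(t)\ge p^0\ge p^1\ge\cdots$ such that $p^j$ decides $\dot f\restriction(|t|+1+j)$. The decided values define $f^t$. Choose $n_0<n_1<\cdots$ such that the sets $S_j=\operatorname{succ}_{p^j}(t)\cap\Gamma_{|t|,n_j}$ satisfy $n_j-\operatorname{def}(S_j)\ge j$. Keep the successors in $\bigcup_jS_j$, and put $p(t^\frown k)=(p^j)_{t^\frown k}$ for $k\in S_j$. The resulting tree reads $\dot f$. ∎

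## 5. Preservation

Code a task of class $c$ by the sequence $(c,\tau(0),\tau(1),\dots)$ in $\omega^\omega$. The tasks form a closed set. The relations $\sqsubseteq_n$ are arithmetical and increase with $n$, and each set $\{\tau:\tau\sqsubseteq_ny\}$ is closed. Together with (T2), these are the hypotheses of the preservation theorem quoted below.

Say that $y$ *covers* a model $N$ if $\tau\sqsubseteq y$ for every task $\tau\in N$. A forcing $P$ *preserves* $\sqsubseteq$ if the following holds. Suppose that:

- $N$ is a countable elementary submodel of a large $H(\chi)$, $P\in N$, and $y$ covers $N$;
- $\dot\tau_0,\dots,\dot\tau_{s-1}\in N$ are names for tasks;
- $(p_j)\in N$ is a decreasing sequence, and $p_j$ forces the code of $\dot\tau_i$ to agree with that of the task $\tau_i$ in its first $j$ places;
- $\tau_i\sqsubseteq_{n_i}y$ for $i<s$.

Then some $N$-generic $q\le p_0$ forces that $y$ covers the generic extension of $N$ and that $\dot\tau_i\sqsubseteq_{n_i}y$ for $i<s$.

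By (T2), such a forcing is proper, and every task in its extension satisfies $\tau\sqsubseteq y$ for some ground-model $y$.

**Preservation theorem** (Shelah [S, XVIII §3]; see [Go, §5] or [BJ, Theorem 6.1.13]). *A countable support iteration of forcings that preserve $\sqsubseteq$ preserves $\sqsubseteq$.*

**Lemma 5.1.** *Let $M\subseteq K_l$ be positive. For $i<s$ and $k\in M$, let $\tau_i^k$ be tasks of a common class, with $\tau_i^k\to\tau_i$ as $k$ leaves finite sets. There is a task $\sigma$ such that, whenever $\sigma\sqsubseteq y$ and $\tau_i\sqsubseteq_{n_i}y$ for all $i<s$, the set*
$$\{k\in M:(\forall i<s)\ \tau_i^k\sqsubseteq_{n_i}y\}$$
*is positive.*

*Proof.* Choose distinct integers $e_j$ such that the sets $S_j=M\cap\Gamma_{l,e_j}$ satisfy $e_j-\operatorname{def}(S_j)\ge j$, and $\tau_i^k\restriction j=\tau_i\restriction j$ for all $k\in S_j$ and $i<s$. Apply Lemma 3.1 to $S_j$ and the termwise intersections $\bigcap_{i<s}\tau_i^k$. This gives tasks $\sigma_j$ of a common class. By (T1), $\sigma(m)=\bigcap_{j\le m}\sigma_j(m)$ defines a task.

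Suppose $\sigma\sqsubseteq_ny$ and $j\ge n$. Then $\sigma_j\sqsubseteq_jy$. So $S_j$ has a subset of defect at most $\operatorname{def}(S_j)+1$ on which $\tau_i^k\sqsubseteq_jy$ for all $i$. Since $\tau_i^k$ and $\tau_i$ agree below $j$, we get $\tau_i^k\sqsubseteq_{n_i}y$ on this subset. The union of these subsets is positive. ∎

**Proposition 5.2.** *For every array $\mathbf\Gamma$, and for both choices of $G$, the forcing $\mathbb L(\mathbf\Gamma)$ preserves $\sqsubseteq$.*

*Proof.* Take data as in the definition. After discarding the first term of $(p_j)$, we may assume that $p_j$ decides the classes of the $\dot\tau_i$ and forces $\dot\tau_i(m)=\tau_i(m)$ for $m<j$.

Working in $N$, choose $p'_j\le p_j$ reading all $\dot\tau_i$, $i<s$. Let $\tau_{i,j}$ be the limit of $\dot\tau_i$ at the stem of $p'_j$. It is a task of the same class as $\tau_i$, and it agrees with $\tau_i$ below $j$. By (T1), the sequence
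$$m\mapsto\bigcap_{j\le m}\bigcap_{i<s}\tau_{i,j}(m)$$
is a task in $N$. Since $y$ covers $N$, for large $j$ we have $\tau_{i,j}\sqsubseteq_jy$, and hence $\tau_{i,j}\sqsubseteq_{n_i}y$, for all $i<s$. Fix such a $j$ and put $p^*=p'_j$.

Let $\dot\tau_s,\dot\tau_{s+1},\dots$ list all names in $N$ that are forced to be tasks of a specified class. Every task in the extension of $N$ is the value of one of them. Let $D_0,D_1,\dots$ list the open dense sets in $N$.

We build a pure extension $q$ of $p^*$ level by level. A node $t$ at height $e$ above the stem will carry a condition $p(t)\in N$ with stem $t$, and integers $n_i(t)$ for $i<s+e$. We require that $p(t)$ reads these $\dot\tau_i$ and that their limits satisfy
$$\tau_i^t\sqsubseteq_{n_i(t)}y.\tag{5}$$
At the stem use $p^*$ and the given $n_i$.

Given $t$, choose in $N$ a pure extension $p'(t)$ of $p(t)$ that reads $\dot\tau_{s+e}$ and satisfies Lemma 4.1(1) for $D_e$. The task $\tau_{s+e}^t$ lies in $N$, so we can choose $n_{s+e}(t)$ satisfying (5). Apply Lemma 5.1 to the limits $\tau_i^{t^\frown k}$, $i\le s+e$, at the successors of $t$ in $p'(t)$. By elementarity the task $\sigma$ can be taken in $N$, so $\sigma\sqsubseteq y$. Hence a positive set of successors $k$ satisfy $\tau_i^{t^\frown k}\sqsubseteq_{n_i(t)}y$ for all $i\le s+e$. Keep these, and put
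$$p(t^\frown k)=p'(t)_{t^\frown k}\in N,\qquad n_i(t^\frown k)=n_i(t).$$

The resulting tree $q$ is a condition, and $q_t\le p'(t)$ for every node $t$. Every branch of $q$ passes through a node $u$ with $q_u$ below a member of $D_e\cap N$. So $D_e\cap N$ is predense below $q$, and $q$ is $N$-generic.

Finally, once $n_i(t)$ is defined, (5) holds with this same integer at all nodes of $q$ above $t$. By the first clause in the definition of reading, $q_t\Vdash\dot\tau_i\sqsubseteq_{n_i(t)}y$. This gives both remaining requirements. ∎

## 6. Mapping uncountable sets onto a product

Use the usual metrics on $\mathbb T$ and $2^\omega$. The next lemma is essentially Laver's [L].

**Lemma 6.1.** *Let $\ell$ be a Laver real over $V$, and let $X\in V$ be an uncountable subset of $G$. In $V[\ell]$, if $\operatorname{diam}Y_i\le2^{-\ell(i)}$ for all $i$, then some $x\in X$ lies in only finitely many $Y_i$.*

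*Proof.* We may assume that the $Y_i$ are nonempty. Let $\dot u_i$ name a binary expansion of a point of $Y_i$. Below any condition, find $p$ reading $(\dot u_i)_i$ as an element of $2^{\omega\times\omega}$, with limits $(u_i^t)_i$. Choose $x\in X$ different from the countably many points with expansions $u_{|t|}^t$.

For each node $t$, choose $j_t$ so that every point with an expansion beginning with $u_{|t|}^t\restriction j_t$ has distance greater than $2^{-j_t}$ from $x$. Delete the finitely many successors $k$ for which $k<j_t$, or for which $p_{t^\frown k}$ does not force $\dot u_{|t|}$ to begin in this way. The resulting condition forces $x\notin Y_i$ for almost all $i$. ∎

Work in $V[\ell]$. Put
$$\Phi_n=n(nr_n)^{2r_n},\qquad L_n=n+\max\{\ell(i):i\le\Phi_0+\dots+\Phi_n\}.$$
An *$n$-cell* is one of the $2^{L_n}$ dyadic arcs or cylinders of level $L_n$ in $G$. Listing cells in order of $n$ and applying Lemma 6.1 gives:

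**(∗)** If each $Z_n$ is a union of at most $\Phi_n$ many $n$-cells, then every uncountable $X\subseteq G$ from $V$ has a point lying in only finitely many $Z_n$.

We now define an array, and a map $\varphi_k:G\to H_m$ for each $k\in\Gamma_{m,n}$.

- If $G=2^\omega$, let $\Gamma_{m,n}=\operatorname{Hom}(\mathbb F_2^{L_n},H_m)$ and $\varphi_k(x)=k(x\restriction L_n)$.
- If $G=\mathbb T$, let $\Gamma_{m,n}=\mathbb Z/2^{L_n}$, with elements represented by the integers $2^{L_n}\le k<2^{L_n+1}$. Let $\varphi_k(x)=h$ when $kx\in[h/b_m,(h+1)/b_m)$ modulo 1.

Write $\mathbb Q_G(\ell)$ for the corresponding forcing $\mathbb L(\mathbf\Gamma)$.

**Lemma 6.2.** *For each $m$ there is $\gamma_m>0$ such that the following holds for all large $n$. If $\nu$ is a probability measure on $\Gamma_{m,n}$ with $\|\nu\|_{r_n}\le r_n$, then for all $x$ outside a union of at most $\Phi_n$ many $n$-cells,*
$$\nu\{k:\varphi_k(x)=h\}\ge\gamma_m\quad\text{for every }h\in H_m.$$

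*Proof.* Write $b=b_m$ and $r=r_n$.

*The Cantor group.* Fix a nontrivial character $\psi$ of $H_m$. The characters $k\mapsto\psi(k(v))$ of $\Gamma_{m,n}$ are distinct for distinct $v\in\mathbb F_2^{L_n}$. So $|\hat\nu|\ge1/(2b)$ on at most $(2br)^{2r}$ of them. Discard the corresponding cells for all $\psi$. For $n\ge2b$ this discards at most $\Phi_n$ cells. On the remaining cells, Fourier inversion in $H_m$ gives the claim with $\gamma_m=1/(2b)$.

*The circle.* Choose a real trigonometric polynomial
$$P(u)=2\gamma_m+\sum_{0<|t|\le D}c_te^{2\pi itu}\le\mathbf 1_{[0,1/b)}(u)$$
with $\gamma_m>0$. Choose $\kappa\in(0,1)$ with $\kappa\sum|c_t|\le\gamma_m$. These choices depend only on $m$. Put $L=2^{L_n}$ and $g(x)=\sum_k\nu(k)e^{2\pi ikx}$. If $|g(tx)|<\kappa$ for $1\le t\le D$, then
$$\nu\{k:\varphi_k(x)=h\}\ge\sum_k\nu(k)P(kx-h/b)\ge\gamma_m.$$
Call the other points $x$ bad.

An equation in $\mathbb Z$ also holds modulo $L$, so (1) gives $\int_{\mathbb T}|g|^{2r}\le r^{2r}/L$. Hence the set
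$$O=\{x:|g(tx)|\ge\kappa/2\text{ for some }1\le t\le D\}$$
has measure at most $D(2r/\kappa)^{2r}/L$. Each function $x\mapsto g(tx)$ is $4\pi DL$-Lipschitz. So a cell containing a bad point meets $O$ in measure at least $\kappa/(8\pi DL)$. There are at most $8\pi D^2\kappa^{-1}(2r/\kappa)^{2r}$ such cells, and this is at most $\Phi_n$ for large $n$. ∎

**Proposition 6.3.** *Let $(k_m)$ be the generic branch for $\mathbb Q_G(\ell)$ over $V[\ell]$, and let $X\in V$ be an uncountable subset of $G$. For every $y\in\prod_mH_m$ in $V[\ell][(k_m)]$, there is $x\in X$ with $\varphi_{k_m}(x)=y(m)$ for almost all $m$.*

*Proof.* Work in $V[\ell]$. Below any condition take $p$ reading $\dot y$. Each $p_t$ decides $\dot y(|t|)$, say as $h_t$. Put $S_{t,n}=\operatorname{succ}_p(t)\cap\Gamma_{|t|,n}$.

There are only countably many nodes. So we can choose pairwise disjoint infinite sets $D_t\subseteq\omega$ such that $n-\operatorname{def}(S_{t,n})$ is nonnegative on $D_t$ and tends to infinity along it. We may assume that Lemma 6.2 applies to $m=|t|$ and every $n\in D_t$.

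For $n\in D_t$, take a measure witnessing the defect of $S_{t,n}$, and let $Z_n$ be its exceptional set from Lemma 6.2. For other $n$ put $Z_n=\emptyset$. By (∗), choose $x\in X$ lying in only finitely many $Z_n$.

Fix $t$. By (4), for almost all $n\in D_t$,
$$\operatorname{def}\{k\in S_{t,n}:\varphi_k(x)=h_t\}\le\operatorname{def}(S_{t,n})+\lceil\log_2(1/\gamma_{|t|})\rceil.$$
So the successors $k$ of $t$ with $\varphi_k(x)=h_t$ form a positive set. Keeping only these at every node gives a condition that forces the conclusion. ∎

## 7. Proof of Theorem A

Over a model of CH, perform a countable support iteration of length $\omega_2$, repeating these four steps:

1. add a Laver real $\ell$;
2. force with $\mathbb Q_{\mathbb T}(\ell)$;
3. add a Laver real $\ell'$;
4. force with $\mathbb Q_{2^\omega}(\ell')$.

Every iterand has the form $\mathbb L(\mathbf\Gamma)$, so it is proper and of size continuum. By the standard theory, the iteration is proper and $\aleph_2$-c.c., it forces $\mathfrak c=\aleph_2$, and every $\omega_1$-sequence of reals appears in an intermediate model $V_\alpha$.

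Let $G\in\{\mathbb T,2^\omega\}$, and let $X\subseteq G$ be uncountable in the final model. We may assume that $X=\{x_\xi:\xi<\omega_1\}$, with an injective enumeration in $V_\alpha$, and that the next two iterands add a Laver real $\ell$ and a $\mathbb Q_G(\ell)$-generic branch $(k_m)$.

Over $V_{\alpha+2}$, the rest of the forcing is equivalent to a countable support iteration of forcings $\mathbb L(\mathbf\Gamma)$. By Proposition 5.2 and the preservation theorem, every task $\tau$ in the final model satisfies $\tau\sqsubseteq y$ for some $y\in V_{\alpha+2}$. Applying Proposition 6.3 to the tails of $X$, we obtain in the final model:

**(∗∗)** For every task $\tau$ there are uncountably many $x\in X$ such that $\varphi_{k_m}(x)\in\tau(m)$ for almost all $m$.

**The closed sets.** If $G=2^\omega$, put $C_m=\varphi_{k_m}^{-1}(A_m)$. If $G=\mathbb T$, put
$$C_m=\Big\{u:k_mu\in\bigcup_{h\in A_m}\Big[\frac{h-1}{b_m},\frac{h+1}{b_m}\Big]\Big\}.$$
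In both cases $C_m$ is closed, and
$$\varphi_{k_m}(z)-\varphi_{k_m}(x)\in A_m\ \Longrightarrow\ z-x\in C_m.\tag{6}$$
Let $F_n=\bigcap_{m\ge n}C_m$.

**Each $F_n$ is null.** By absoluteness we may check this in $V_{\alpha+2}$. Since $J\ge8$, we have $|A_m|/b_m\le9/16$.

For $G=2^\omega$, the map $x\mapsto(\varphi_{k_m}(x))_m$ is a continuous homomorphism into $\prod_mH_m$. By Proposition 6.3 its compact image has countable index, and hence positive Haar measure. Preimages of nullsets are therefore null. In particular $F_n$ is null.

For $G=\mathbb T$, independence applied to $T=\{0,1\}$ gives $|A_m\cap(A_m-1)|/b_m\ge7/32$. So in every arc of length $1/k_m$, the set $C_m$ has relative measure
$$|A_m\cup(A_m-1)|/b_m\le29/32.$$
Deleting finitely many successors at each node shows that $k_m\to\infty$ is forced. Thus $F_n$ has no density points and is null.

**Some $F_n$ works.** Otherwise, for each $n$ choose $z_n\in G$ such that $z_n-x\in F_n$ for only countably many $x\in X$. By Lemma 2.2(1),
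$$\tau(m)=E(\{\varphi_{k_m}(z_n):n\le m\})$$
defines a task of class 0. By (∗∗), choose $x\in X$ outside all these countable sets, and $n$, such that $\varphi_{k_m}(x)\in\tau(m)$ for all $m\ge n$. Then (6) gives $z_n-x\in F_n$, a contradiction.

This proves the theorem for $\mathbb T$ and $2^\omega$. If $X\subseteq\mathbb R^d$ is uncountable, some coordinate map $\mathbb R^d\to\mathbb T$ sends $X$ to an uncountable set. The preimage of a closed nullset that works for this image is a closed nullset that works for $X$. ∎

## 8. Proof of Theorem B

The notation in this section is independent of the preceding ones. It suffices to treat $G\in\{\mathbb T,2^\omega\}$, since the lift to $[0,1)$ of a strongly meager subset of $\mathbb T$ is strongly meager in $\mathbb R$. Let $\mu$ be Haar probability measure on $G$.

We use the multidimensional Sperner theorem [GRS]: *given $\beta>0$ and $d$, for all large $D$, every family of at least $\beta2^D$ subsets of a $D$-element set contains all the sets $u_0\cup\bigcup_{i\in I}u_i$, $I\subseteq\{1,\dots,d\}$, for some pairwise disjoint $u_0,\dots,u_d$ with $u_1,\dots,u_d$ nonempty.*

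### Cubes

Let $e_i=2^{-i-1}$ in $\mathbb T$, and let $e_i$ be the $i$-th unit vector in $2^\omega$. We shall partition $\omega$ into consecutive finite intervals $I_j$. Let $G_j$ be the finite subgroup generated by the $e_i$ with $i\in I_0\cup\dots\cup I_j$. Then $Q=\bigcup_jG_j$ is a countable dense subgroup. Put
$$\beta_0=\tfrac12,\qquad\beta_{j+1}=\beta_j2^{-|G_j|-1},\qquad\mathcal D_j=\{S\subseteq G_j:|S|\ge\tfrac12\beta_j|G_j|\}.$$
Note that $\beta_j$ is determined before $I_j$ is chosen.

A *$j$-cube of dimension $d\ge1$* is the set of all $2^d$ subsums, including 0, of elements $v_1,\dots,v_d$, where $v_l=\sum_{i\in u_l}e_i$ for pairwise disjoint nonempty sets $u_l\subseteq I_j$.

Let $W$ be a $j$-cube and $S\in\mathcal D_j$. By averaging over $G_j$, the set $S$ has density at least $\beta_j/2$ in some translate of $W$. If the dimension of $W$ is large enough in terms of $\beta_j$ and $d$, the Sperner theorem shows that $S$ contains a translate of a $d$-dimensional subcube of $W$. Repeating this gives an increasing function $f_j$ with $f_j(d)>d$, depending only on $j$ and $\beta_j$, such that:

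**(C)** Given a $j$-cube of dimension at least $f_j(d)$ and at most $(j+1)2^j$ members of $\mathcal D_j$, there is a $d$-dimensional subcube of which each of these members contains a translate.

Choose $|I_j|=f_j^j(1)$, where the exponent denotes iteration. The *height* of a $j$-cube is the largest $h$ such that its dimension is at least $f_j^h(1)$.

### The set

Let $Y_j$ be the finite set of subfamilies of $\mathcal D_j$ of size at most $j+1$. Fix slaloms $\prod_j\mathcal S_\alpha(j)$, $\alpha<\omega_1$, covering $\prod_jY_j$. Under CH, list all slaloms in this product.

Construct sequences $(W_j^\alpha)_j$ of $j$-cubes, for $\alpha<\omega_1$, such that:

1. the height of $W_j^\alpha$ tends to infinity with $j$;
2. if $\xi<\alpha$, then $W_j^\alpha\subseteq W_j^\xi$ for almost all $j$;
3. for almost all $j$, every $S\in\bigcup\mathcal S_\alpha(j)$ contains a translate of $W_j^\alpha$.

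To get (1) and (2), use the full cubes at stage 0 and the previous sequence at a successor stage. At a limit stage take $\xi_n\nearrow\alpha$, and use $W_j^{\xi_n}$ for $j_n\le j<j_{n+1}$, where $(j_n)$ increases sufficiently fast. Then get (3) from (C), lowering each height by at most one.

The sets $\{\sum_jv_j:v_j\in W_j^\alpha\}$ are uncountable. Choose distinct points $x_\alpha$ from them, and put $X=\{x_\alpha:\alpha<\omega_1\}$.

### The set is strongly meager

Work in the original model, or in any $\omega_1$-preserving extension in which the listed slaloms still cover $\prod_jY_j$. Given a nullset $N$, we find $z$ with $(z+X)\cap N=\emptyset$. Applied to $-N$, this shows that $X+N\ne G$.

We may assume $N+Q=N$. Choose a compact set $B_0$ disjoint from $N$ with $\mu(B_0)>1/2$.

For $l\le\omega$, say that $(S_j)_{j<l}$ *fits* a compact set $B$ if $S_j\in\mathcal D_j$ for $j<l$, and
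$$\mu\{z:z+S_0+\dots+S_{j-1}\subseteq B\}>\beta_j\quad\text{for all finite }j\le l.\tag{7}$$
The empty sum is $\{0\}$, so the empty sequence fits $B_0$.

*Every finite sequence fitting $B$ extends to an infinite one.* Let $Z$ be the set in (7) for $j=l$, and put $S(z)=\{v\in G_l:z+v\in Z\}$. The mean density of $S(z)$ in $G_l$ is $\mu(Z)>\beta_l$. So $S(z)\in\mathcal D_l$ on a set of measure greater than $\beta_l/2$. Some value $S_l\in\mathcal D_l$ is then taken on a set of measure greater than $\beta_{l+1}$. This $S_l$ extends the sequence by one term, and we repeat.

Take a countable elementary submodel $M$ of a large $H(\chi)$ containing $B_0$ and all the sequences constructed above. Let $\delta=M\cap\omega_1$. By elementarity, each element of $M\cap\prod_jY_j$ lies in a slalom with index below $\delta$. Properties (2) and (3) of the cubes give:

**(D)** If $(\mathcal A_j)_j\in M\cap\prod_jY_j$, then for almost all $j$ every member of $\mathcal A_j$ contains a translate of $W_j^\delta$.

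Choose an infinite sequence $(S_j^0)_j\in M$ fitting $B_0$. By (D), replacing finitely many $W_j^\delta$ by $\{0\}$ gives a sequence $(W_j)$ such that every $S_j^0$ contains a translate of $W_j$. Call a sequence $(S_j)$ *good* if $S_j$ contains a translate of $W_j$ for every $j$.

Enumerate $\{x_\alpha:\alpha<\delta\}$ as $\{u_n:n<\omega\}$. We construct decreasing compact sets $B_n\in M$, each fitted by a good sequence $(S_j^n)_j\in M$, such that
$$B_{n+1}+u_n\subseteq B_0+Q.\tag{8}$$

Suppose $B_n$ and $(S^n_j)_j$ are given. For each $l$ choose $q_l\in Q$ with $u_n+q_l$ so close to 0 that $(S_j^n)_{j<l}$ still fits
$$B^{(l)}=B_n\cap(B_n-u_n-q_l).$$
This is possible because translation is continuous in measure and only finitely many strict inequalities (7) are involved. Extend this finite sequence to an infinite sequence $(S_j^{(l)})_j$ fitting $B^{(l)}$. By elementarity, the whole sequence of these choices can be taken in $M$.

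Apply (D) to $\mathcal A_j=\{S_j^{(l)}:l\le j\}$. For large $l$, each $S_j^{(l)}$ with $j\ge l$ contains a translate of $W_j$. For $j<l$ the same holds because $S_j^{(l)}=S_j^n$. Thus $(S_j^{(l)})_j$ is good for large $l$. Fix such an $l$, and put $B_{n+1}=B^{(l)}$ and $S_j^{n+1}=S_j^{(l)}$.

Now consider the compact sets
$$Z_n=\{z:z+W_0+\dots+W_n\subseteq B_n\}.$$
They are nonempty by goodness and (7). They decrease because the $B_n$ decrease and $0\in W_j$ for all $j$. Choose $z\in\bigcap_nZ_n$, and put $K=\{\sum_jv_j:v_j\in W_j\}$. Since the $B_n$ are closed,
$$z+K\subseteq\bigcap_nB_n.$$

In particular $z\in\bigcap_nB_n$, so (8) gives $z+x_\alpha\in B_0+Q$ for $\alpha<\delta$. For $\alpha\ge\delta$, property (2) of the cubes gives $x_\alpha\in K+Q$, so again $z+x_\alpha\in B_0+Q$. As $B_0+Q$ is disjoint from $N$, we have $(z+X)\cap N=\emptyset$.

This proves the first two assertions of Theorem B. The Laver, Mathias and Miller models are proper extensions of models of CH with the Laver property [BJ, Chapters 6–7], so the last assertion follows. ∎
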